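\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\modu}{\operatorname{mod}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

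\begin{document}

\title{Valuations of generic modules and nilpotency of the infinite radical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kerner and Skowro\'nski conjectured that a finite-dimensional algebra over an algebraically closed field is domestic whenever the infinite radical of its module category is nilpotent. We prove this conjecture. More precisely, we show that every non-domestic algebra has an infinite ascending chain of non-zero finite-dimensional modules in which each inclusion belongs to the infinite radical. Over a tame algebra, such chains exist inside all but finitely many generic modules.

The proof uses valuations, the degree functions by which Fang and Gorsky reduce exact structures and degenerate Hall algebras. We attach a valuation to each generic module and compare these valuations with the relations given by Auslander--Reiten conflations.
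\end{abstract}

\maketitle

\section{Introduction}

\subsection{The infinite radical and representation type}

Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$. The \emph{radical} of $\modu A$ is the ideal $\rad$ generated by the non-isomorphisms between indecomposable modules. The \emph{infinite radical} is
$$\rad^\infty=\bigcap_{n\geq1}\rad^n .$$
It is the part of the module category that the Auslander--Reiten quiver does not record, and its size reflects the representation type. By a theorem of Auslander, $\rad^\infty=0$ precisely when $A$ is representation-finite, see \cite{ARS}. Coelho, Marcos, Merklen and Skowro\'nski \cite{CMMS1} showed that $(\rad^\infty)^2=0$ already forces finite type. Higher powers can vanish in infinite type: for a Euclidean quiver one has $(\rad^\infty)^3=0$.

Kerner and Skowro\'nski \cite{KS} proved in 1991 that an algebra with nilpotent infinite radical is tame, and they conjectured that it is \emph{domestic}. This means that one finite list of one-parameter families, together with their self-extensions, accounts for almost all indecomposables in every dimension.

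The conjecture has been verified for classes of algebras whose module categories are well understood. These include standard self-injective algebras \cite{KS}, cycle-finite algebras \cite{Sk} and special biserial algebras \cite{Sch}. Algebras with $(\rad^\infty)^3=0$ were studied in \cite{CMMS2}, and recent work on the radical of skew-gentle algebras can be found in \cite{Sa}. We prove the conjecture for all algebras, under hypotheses weaker than nilpotency.

\begin{thmx}[= Theorem \ref{thm:KS}]\label{A}
Suppose that $\bigcap_{m\geq1}(\rad^\infty)^m=0$, or that $\rad^\infty$ is left or right T-nilpotent. Then $A$ is domestic. In particular, an algebra with nilpotent infinite radical is domestic.
\end{thmx}

The long non-zero compositions needed for this are compositions of monomorphisms.

\begin{thmx}[= Theorem \ref{thm:chain}]\label{B}
If $A$ is not domestic, there is an infinite chain $0\neq N_0\subset N_1\subset N_2\subset\cdots$ of finite-dimensional $A$-modules such that every inclusion $N_i\to N_{i+1}$ lies in $\rad^\infty$.
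\end{thmx}

\subsection{Generic modules}

Crawley-Boevey \cite{CB2} showed that the one-parameter families of a tame algebra correspond to its generic modules, and that the algebra is domestic if and only if there are finitely many of these. We find the chains of Theorem \ref{B} inside generic modules.

\begin{thmx}[= Theorem \ref{thm:generic}]\label{C}
Let $A$ be tame. All but finitely many generic $A$-modules $G$, up to isomorphism, have the following property: each finite-dimensional submodule $N\subset G$ lies in a finite-dimensional submodule $N'\subset G$ such that the inclusion $N\to N'$ belongs to $\rad^\infty$.
\end{thmx}

Exceptions do occur, already for the Kronecker quiver (Example \ref{ex:Kronecker}).

\subsection{Valuations and Auslander--Reiten conflations}

Fang and Gorsky \cite{FG} call a function on an exact category a \emph{valuation} if it is additive on direct sums and subadditive on conflations. Their central observation is that a valuation induces a non-negative additive function on the abelian category of defects. Its kernel is a Serre subcategory, and so defines a smaller exact structure. They combine this with the duality between the valuations $\dim\Hom(U,-)$ and the Auslander--Reiten (AR) conflations, which goes back to Auslander \cite{Aus} and was developed for exact categories by Enomoto \cite{En}. Additive functions attached to generic modules are due to Crawley-Boevey \cite{CB3}, who calls them characters.

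We use these ideas to count generic modules. A generic module $G$ of a tame algebra contains finite-dimensional submodules $M_n$, analogous to the preprojective Kronecker modules, whose normalized valuations converge to that of $G$. Suppose that a positive proportion of $M_n$ consists of summands from a set $\cX$ of indecomposables. These summands then have a non-zero limit valuation of their own. Limits coming from different generic modules are linearly independent, as one sees by looking at their kernels. On the other hand, if the AR conflations inside $\cX$ leave only finitely many degrees of freedom, all such limits lie in a finite-dimensional space. Such a set $\cX$ therefore involves only finitely many generic modules (Proposition \ref{prop:finite}).

We remove one set of this kind from the AR quiver. What remains is controlled by the structure theory of Happel--Preiser--Ringel \cite{HPR}, Zhang \cite{Zh} and Liu \cite{Liu}. There we measure the morphisms to $G$ modulo the infinite radical. If they do not vanish, they give a subadditive function, which restricts the shape of the quiver as in the work of Webb \cite{We}. For the shapes that survive, the morphism spaces from a fixed module to the indecomposables have bounded dimension modulo $\rad^\infty$. This is incompatible with the action of the field $k(t)$ on $G$.

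\subsection{Structure of the paper}

Section \ref{sec:prelim} recalls what we need on the radical and on valuations. In Section \ref{sec:generic}, we attach valuations to generic modules and prove the counting statement. Section \ref{sec:quiver} is concerned with infinite paths in the AR quiver of an arbitrary algebra. The main theorems are proved in Section \ref{sec:main}. Section \ref{sec:examples} discusses their limits.

\subsection{Conventions}

The field $k$ is algebraically closed. We write $\modu A$ for the category of finite-dimensional left $A$-modules, $\ind A$ for a set of representatives of its indecomposables, and $D=\Hom_k(-,k)$. Conflations are short exact sequences in $\modu A$. Dimensions are taken over $k$ unless another field is indicated. Representation-finite algebras count as domestic, and ``almost all'' means all but finitely many.

\section{The radical and valuations}\label{sec:prelim}

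\subsection{The Auslander--Reiten quiver}

We refer to \cite{ARS} for AR theory. The AR quiver $\Gamma_A$ has vertex set $\ind A$ and $\dim\rad(X,Y)/\rad^2(X,Y)$ arrows from $X$ to $Y$. It is locally finite. Two modules joined by an arrow are \emph{neighbours}. A \emph{successor} of $X$ is the end of a path, possibly trivial, starting at $X$. For a non-injective $X\in\ind A$, we denote the AR conflation starting at $X$ by
$$X\rightarrowtail E(X)\twoheadrightarrow\tau^{-1}X .$$
For $U,Z\in\modu A$, we put
$$m(U,Z)=\dim\Hom(U,Z)/\rad^\infty(U,Z).$$
We use the following known facts.

\begin{itemize}
\item[(R1)] For fixed $X,Y$, we have $\rad^\infty(X,Y)=\rad^n(X,Y)$ for all large $n$. A radical morphism between indecomposables is, modulo $\rad^\infty$, a sum of compositions of irreducible morphisms along paths of $\Gamma_A$. In particular, for $X,Y\in\ind A$ we have $m(X,Y)=0$ unless $Y$ is a successor of $X$ \cite[V.7]{ARS}.
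\item[(R2)] If $X$ is not injective, the multiplicity of $Y$ in $E(X)$ equals both the number of arrows $X\to Y$ and the number of arrows $Y\to\tau^{-1}X$. Hence $\tau^{-1}$ preserves the number of arrows between non-injective modules.
\item[(R3)] A path is \emph{sectional} if it has no subpath $X\to Y\to\tau^{-1}X$. A composition of irreducible morphisms along a sectional path of length $n$ does not lie in $\rad^{n+1}$ \cite[Section 13]{IT}. By (R1), the sectional paths between two given modules therefore have bounded length.
\end{itemize}

\subsection{Valuations and defects}

Let $w$ be a real-valued function on the isomorphism classes of $\modu A$ that is additive on direct sums. Following \cite{FG}, but allowing real values, we call $w$ a \emph{valuation} if $w\geq0$ and $w(Y)\leq w(X)+w(Z)$ for each conflation $X\rightarrowtail Y\twoheadrightarrow Z$.

A finitely presented functor $F\colon\modu A\to\modu k$ has a projective resolution
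$$0\to\Hom(Z,-)\to\Hom(Y,-)\to\Hom(X,-)\to F\to0$$
induced by an exact sequence $X\to Y\to Z\to0$. When this sequence is a conflation, $F$ is its covariant defect. Put
$$\widetilde w(F)=w(X)-w(Y)+w(Z).$$
As in the proof of \cite[Proposition 4.4]{FG}, Schanuel's lemma and the horseshoe lemma show that $\widetilde w$ is well defined and additive on short exact sequences. We use it on the abelian category of all finitely presented functors, and not only on defects.

For $M\in\modu A$, the function $w^M=\dim\Hom(-,M)$ is a valuation, and
\begin{equation}\label{eq:eval}
\widetilde{w^M}(F)=\dim F(M).
\end{equation}
For $X\in\ind A$, the simple functor $S^X=\Hom(X,-)/\rad(X,-)$ is finitely presented, and $\dim S^X(M)$ is the multiplicity of $X$ as a direct summand of $M$. If $X$ is not injective, $S^X$ is the covariant defect of the AR conflation starting at $X$. The contravariant defect of this conflation gives, for $U\in\ind A$,
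\begin{equation}\label{eq:dual}
\dim\Hom(U,X)-\dim\Hom(U,E(X))+\dim\Hom(U,\tau^{-1}X)=\delta_{U,\tau^{-1}X}.
\end{equation}
Thus the \emph{AR relations} $[X]-[E(X)]+[\tau^{-1}X]$ are linearly independent in the real vector space with basis $\ind A$, cf.\ \cite{Aus} and \cite[Sections 4.2 and 5]{FG}.

\begin{definition}
For $\cX\subseteq\ind A$, let $\Add(\cX)$ be the space of functions $\cX\to\RR$ that vanish on all those AR relations which involve only modules from $\cX$. We say that $\cX$ has \emph{finite rank} if $\Add(\cX)$ is finite-dimensional.
\end{definition}

Finite sets have finite rank. So do finite unions of sets of finite rank, since restriction embeds $\Add(\cX\cup\cX')$ into $\Add(\cX)\oplus\Add(\cX')$.

\section{Valuations of generic modules}\label{sec:generic}

In this section $A$ is tame, and $K=k(t)$.

\subsection{Generic modules and their submodules}

A module is \emph{generic} if it is indecomposable, infinite-dimensional over $k$, and of finite length over its endomorphism ring.

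\begin{theorem}[Crawley-Boevey]\label{thm:CB}
Let $A$ be tame.
\begin{itemize}
\item[(i)] \cite[Theorem D, Corollary E]{CB1} In each dimension, almost all indecomposables lie in homogeneous tubes, and so satisfy $\tau X\cong X$. In particular, a component of $\Gamma_A$ has only finitely many modules of each dimension.
\item[(ii)] \cite[Sections 4 and 5]{CB2} A generic module $G$ has a local endomorphism ring. There are a ring $R=k[t,f^{-1}]$ and an $A$-$R$-bimodule $H$, free of finite rank over $R$, such that $G\cong H\otimes_RK$ and the modules $H_\lambda=H\otimes_RR/(t-\lambda)$, for $f(\lambda)\neq0$, are indecomposable and pairwise non-isomorphic.
\item[(iii)] \cite[Section 5]{CB2} The algebra $A$ is domestic if and only if it has finitely many generic modules up to isomorphism.
\end{itemize}
\end{theorem}

For each generic module $G$, we fix data as in (ii). Then $G$ is a finite-dimensional $K$-vector space, and $K$ acts by $A$-endomorphisms. We obtain a valuation
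$$\rho_G(U)=\dim_K\Hom_A(U,G).$$
We also fix a finite-dimensional $A$-submodule $L\subset G$ that spans $G$ over $K$, and put
$$M_n=M_n(G)=L+tL+\dots+t^nL\subset G .$$
Any morphism from a finite-dimensional module to $G$ takes values in some $M_n$ after multiplication by a suitable non-zero polynomial.

\begin{lemma}\label{lem:limit}
Let $G$ be a generic module.
\begin{itemize}
\item[(i)] For $U\in\modu A$, we have $\dim\Hom(U,M_n)=n\rho_G(U)+O(1)$. Hence $\widetilde{\rho_G}(F)=\lim_n\frac1n\dim F(M_n)$ for each finitely presented functor $F$.
\item[(ii)] For $X\in\ind A$, we have $\widetilde{\rho_G}(S^X)=0$. Hence the multiplicity of $X$ in $M_n$ is $o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sum $\bigoplus_nM_n$ is a graded $k[s,t]$-module, where $s$ acts by the inclusions $M_n\subset M_{n+1}$. It is generated by $M_0=L$. A choice of generators of $U$ embeds $\bigoplus_n\Hom(U,M_n)$ into a finite sum of copies of it, so this graded module is also finitely generated. On setting $s=1$, it becomes the $k[t]$-module $\bigcup_n\Hom(U,M_n)$, which spans $\Hom(U,G)$ over $K$. Its rank is therefore $\rho_G(U)$, and the first claim follows by taking the Hilbert polynomial. The second follows from \eqref{eq:eval}.

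(ii) A presentation of $U$ gives a matrix over $R$ whose kernel over $K$ is $\Hom(U,G)$ and whose kernel at $t=\lambda$ is $\Hom(U,H_\lambda)$. So $\rho_G(U)=\dim\Hom(U,H_\lambda)$ for almost all $\lambda$. Consequently $\widetilde{\rho_G}(S^X)=\dim S^X(H_\lambda)$ for almost all $\lambda$. This number is zero, since $H_\lambda\cong X$ for at most one $\lambda$.
\end{proof}

In the language of \cite{FG}, part (ii) implies that the exact structure cut out by $\rho_G$ contains the maximal admissible exact structure of $\modu A$.

\subsection{Counting generic modules}

For $\cX\subseteq\ind A$ and $M\in\modu A$, let $M^\cX$ be the sum of those summands in a Krull--Schmidt decomposition of $M$ that belong to $\cX$. We say that $\cX$ \emph{carries} the generic module $G$ if
$$\limsup_{n\to\infty}\tfrac1n\dim M_n(G)^\cX>0 .$$

The next lemma separates the Serre subcategories $\ker\widetilde{\rho_G}$. It is a form of Crawley-Boevey's independence of irreducible characters \cite{CB3}. We include the proof.

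\begin{lemma}\label{lem:separate}
Let $G_1,\dots,G_r$ be pairwise non-isomorphic generic modules. The functor $\Hom(A,-)$ has a finite filtration with finitely presented factors such that, on each factor, at most one of the functions $\widetilde{\rho_{G_j}}$ is non-zero.
\end{lemma}

\begin{proof}
An element $x$ of a finite-dimensional module $N$ defines, for any $A$-module $Z$, the subspace
$$F_{N,x}(Z)=\{h(x)\mid h\in\Hom(N,Z)\}\subseteq Z .$$
On $\modu A$, this is a finitely presented subfunctor of $\Hom(A,-)$, with resolution
$$0\to\Hom(N/Ax,-)\to\Hom(N,-)\to F_{N,x}\to0 .$$
Thus $\widetilde{\rho_{G_j}}(F_{N,x})=\dim_KF_{N,x}(G_j)$. Finite sums of such subfunctors are again of this form.

Put $G=\bigoplus_jG_j$ and $B=\End_A(G)$, and let $x\in G$. Choose a finite-dimensional submodule $N\ni x$ for which $\dim_KF_{N,x}(G)$ is minimal. We claim that $F_{N,x}(G)=Bx$. The inclusion $\supseteq$ is clear. Let $y\in F_{N,x}(G)$. By minimality, for each finite-dimensional submodule $N'\supseteq N$ the set of $h\in\Hom(N',G)$ with $h(x)=y$ is non-empty. These sets form a directed inverse system of finite-dimensional affine spaces over $K$, so their inverse limit is non-empty. Hence $y\in Bx$.

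Take a composition series $0=V_0\subset\dots\subset V_l=G$ of $B$-modules. By the claim, there are subfunctors $0=F_0\subseteq\dots\subseteq F_l$ of the above form with $F_a(G)=V_a$. All $\widetilde{\rho_{G_j}}$ vanish on $\Hom(A,-)/F_l$. If $e_j\in B$ is the projection onto $G_j$, then
$$\widetilde{\rho_{G_j}}(F_a/F_{a-1})=\dim_Ke_j(V_a/V_{a-1}).$$
The $G_j$ are pairwise non-isomorphic and have local endomorphism rings. So $B/\rad B$ is a product of $r$ division rings, and exactly one $e_j$ acts non-trivially on each simple $B$-module.
\end{proof}

\begin{proposition}\label{prop:finite}
A set $\cX$ of finite rank carries at most $2\dim_\RR\Add(\cX)$ generic modules, up to isomorphism.
\end{proposition}

\begin{proof}
Suppose that $\cX$ carries pairwise non-isomorphic generic modules $G_1,\dots,G_r$. For each $i$, choose a non-principal ultrafilter on the positive integers along which $\frac1n\dim M_n(G_i)^\cX$ has a positive limit. Taking limits along it, define a valuation
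$$v_i(U)=\lim\tfrac1n\dim\Hom\bigl(U,M_n(G_i)^\cX\bigr).$$
By Lemma \ref{lem:limit}(i) and \eqref{eq:eval}, these limits are finite and
\begin{equation}\label{eq:dominated}
0\leq\widetilde{v_i}\leq\widetilde{\rho_{G_i}},\qquad v_i(A)>0 .
\end{equation}
Since $\widetilde{v_i}$ is additive and positive on $\Hom(A,-)$, it is positive on some factor of the filtration in Lemma \ref{lem:separate}. By \eqref{eq:dominated}, $\widetilde{\rho_{G_i}}$ is positive on this factor. So $\widetilde{\rho_{G_j}}$, and hence $\widetilde{v_j}$, vanish on it for $j\neq i$. Therefore $v_1,\dots,v_r$ are linearly independent.

Put $c=\dim_\RR\Add(\cX)$. By \eqref{eq:dominated} and Lemma \ref{lem:limit}(ii), each $v_i$ vanishes on all AR relations, so $v_i|_\cX\in\Add(\cX)$. For $U\in\ind A\setminus\cX$, the function $\dim\Hom(U,-)|_\cX$ lies in $\Add(\cX)$ by \eqref{eq:dual}. Choose $U_1,\dots,U_{c'}\notin\cX$, with $c'\leq c$, whose functions form a basis of the span of all these functions, and write
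$$\dim\Hom(U,-)|_\cX=\sum_ab_a(U)\,\dim\Hom(U_a,-)|_\cX\qquad(U\notin\cX).$$
Evaluating at $M_n(G_i)^\cX$ and passing to the limit gives $v_i(U)=\sum_ab_a(U)v_i(U_a)$. A linear combination of the $v_i$ is thus determined by its restriction to $\cX$ and its values at the $U_a$. Hence $r\leq 2c$.
\end{proof}

\section{Infinite paths in the Auslander--Reiten quiver}\label{sec:quiver}

In this section $A$ is an arbitrary finite-dimensional algebra.

\subsection{Orbit graphs}

An indecomposable $X$ is \emph{left stable} if $\tau^jX\neq0$ for all $j\geq0$, \emph{right stable} if $\tau^{-j}X\neq0$ for all $j\geq0$, and \emph{periodic} if $\tau^pX\cong X$ for some $p>0$. These properties depend only on the $\tau$-orbit. A component of $\Gamma_A$ is \emph{regular} if it contains no projective and no injective module.

Let $\cN$ be the set of indecomposables that are neither left nor right stable. It is finite, being the union of the $\tau$-orbits that contain both a projective and an injective. A neighbour $Y$ of a periodic module $X$ is periodic or lies in $\cN$. Indeed, if $\tau^pX\cong X$ and $Y$ is, say, right stable, then all $\tau^{-pj}Y$ are among the finitely many neighbours of $X$.

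Let $\cO^+$ be the graph whose vertices are the non-periodic right stable $\tau$-orbits, two orbits being adjacent if they contain neighbouring modules. Define $\cO^-$ in the same way from the non-periodic left stable orbits. For a connected component $\cC$ of one of these graphs, let $|\cC|$ be the full subquiver of $\Gamma_A$ on the union of its orbits.

\begin{theorem}\label{thm:shapes}
The following statements hold.
\begin{itemize}
\item[(i)] \cite{HPR} An infinite connected component of the translation quiver of periodic modules is a stable tube $\ZZ A_\infty/(\tau^p)$.
\item[(ii)] \cite{HPR,Zh} A regular component of $\Gamma_A$ is a stable tube or has the form $\ZZ\Delta$ for a quiver $\Delta$ without oriented cycles.
\item[(iii)] \cite[Section 2]{Liu} If $\cC$ is a component of $\cO^+$ or of $\cO^-$ and $|\cC|$ contains an oriented cycle, then $\cC$ is finite.
\end{itemize}
\end{theorem}

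Liu formulates (iii) for a connected component of the quiver of left (or right) stable modules: if it has an oriented cycle and no periodic module, it meets only finitely many $\tau$-orbits. By (R2), such a component is closed under $\tau$ (respectively $\tau^{-1}$) and meets every orbit in the corresponding $\cC$. This gives the form above.

\begin{lemma}\label{lem:far}
Let $X$ be right stable and non-periodic. For all large $j$, the neighbours of $\tau^{-j}X$ are right stable and non-projective, and $E(\tau^{-j-1}X)\cong\tau^{-1}E(\tau^{-j}X)$.
\end{lemma}

\begin{proof}
Only finitely many modules are neighbours of a projective or of an injective. If $\tau^{-j}X$ has a neighbour $Y$ such that $\tau^{-i}Y$ is injective, with $i\geq0$, then $\tau^{-j-i}X$ is a neighbour of this injective by (R2). Since $X$ is not periodic, the first claim follows. For large $j$, the module $E(\tau^{-j}X)$ thus has no injective summand and $E(\tau^{-j-1}X)$ has no projective summand. Now (R2) gives the second claim.
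\end{proof}

\subsection{A set of finite rank}

Choose a module $X_x$ in each non-periodic $\tau$-orbit $x$. For a finite component $\cC$ of $\cO^+$, put
$$\cR^+(\cC)=\{\tau^{-j}X_x\mid x\in\cC,\ j\geq0\}.$$
For a finite component of $\cO^-$, define $\cR^-(\cC)$ with $\tau^j$ in place of $\tau^{-j}$. Let $\cP$ be the set of periodic modules lying in non-regular components of $\Gamma_A$. We define
$$\cX_0=\cN\cup\cP\cup\bigcup_\cC\cR^+(\cC)\cup\bigcup_{\cC'}\cR^-(\cC'),$$
where $\cC$ and $\cC'$ run over the finite components of $\cO^+$ and $\cO^-$ that lie in non-regular components of $\Gamma_A$.

\begin{proposition}\label{prop:X0}
The set $\cX_0$ has finite rank, and only finitely many arrows of $\Gamma_A$ join it to its complement.
\end{proposition}

\begin{proof}
We show that $\cX_0$ is a finite union of sets with both properties. Finite sets, such as $\cN$, have them.

Each connected component of the translation quiver $\cP$ contains a neighbour of $\cN$, so there are finitely many such components. All arrows joining one of them to its complement have an end in $\cN$. An infinite one is a stable tube by Theorem \ref{thm:shapes}(i), and almost all of its meshes are AR relations of $\modu A$. A function vanishing on these relations is determined by its values on finitely many rows at the mouth of the tube. So the tube has finite rank.

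Let $\cC$ be a component of $\cO^+$ inside a non-regular component of $\Gamma_A$. Then $|\cC|$ contains a projective, or one of its modules has a neighbour that is not right stable. In the latter case, (R2) shows that $|\cC|$ contains a neighbour of an injective. Hence there are finitely many such $\cC$.

Suppose that $\cC$ is finite, with $c$ vertices, and write $\cR=\cR^+(\cC)$. By Lemma \ref{lem:far}, there is $j_0$ such that, for $x\in\cC$ and $j\geq j_0$, all neighbours of $\tau^{-j}X_x$ lie in $\cR$ and $E(\tau^{-j-1}X_x)\cong\tau^{-1}E(\tau^{-j}X_x)$. In particular, only finitely many arrows join $\cR$ to its complement.

The real vector space $V$ with basis $\cR$ is a free $\RR[z]$-module of rank $c$, where $z$ acts as $\tau^{-1}$. Let $\gamma_x\in V$ be the AR relation starting at $\tau^{-j_0}X_x$. Then $z^i\gamma_x$ is the AR relation starting at $\tau^{-j_0-i}X_x$. Since AR relations are linearly independent, the $\gamma_x$ generate a free submodule $V'$ of rank $c$. Hence $V/V'$ is finite-dimensional over $\RR$. The space $\Add(\cR)$ embeds into its dual, so $\cR$ has finite rank. The sets $\cR^-(\cC')$ are treated dually.
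\end{proof}

\subsection{Paths leaving $\cX_0$}

\begin{definition}
An indecomposable module is \emph{clear} if all its successors are right stable and non-projective. It is \emph{remote} if it lies in a regular component of $\Gamma_A$, or if it is clear and its orbit belongs to an infinite component of $\cO^+$.
\end{definition}

Remote modules are clear, and successors of clear modules are clear.

\begin{lemma}\label{lem:clear}
Let $\cC$ be an infinite component of $\cO^+$. Every infinite path $U_0\to U_1\to\cdots$ in $|\cC|$ contains a clear module.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal B$ be the finite set of indecomposables that are projective or are neighbours of an injective. For each $i\geq1$, the path from $U_0$ to $U_i$ can be continued inside $|\cC|$ to a module $X$ that is projective or has an arrow to a module that is not right stable. In the second case, $\tau^{-j}X\in\mathcal B$ for some $j\geq0$. If $Y\to X$ is the last arrow used so far, we continue along $X\to\tau^{-1}Y\to\tau^{-1}X\to\cdots$ to $\tau^{-j}X$. It follows that some $W\in\mathcal B$ is the end of arbitrarily long paths in $|\cC|$ starting at $U_0$.

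Fix one of them, say $U_0=Y_0\to\dots\to Y_c=W$ with $c\geq1$. By (R2), there is a path
$$W=Y_c\to\tau^{-1}Y_{c-1}\to\tau^{-2}Y_{c-2}\to\dots\to\tau^{-c}U_0 .$$
So $|\cC|$ contains paths from $U_0$ to $\tau^{-c}U_0$ of arbitrarily large length $l>2c$.

If a path from $\tau^{-a}U_0$ to $\tau^{-c}U_0$ has a subpath $X\to Y\to\tau^{-1}X$, delete these two arrows and apply $\tau^{-1}$ to the part before them. This gives a path from $\tau^{-a-1}U_0$ to $\tau^{-c}U_0$ that is shorter by two. Starting with $a=0$, this operation cannot be performed $c$ times, because $|\cC|$ has no oriented cycle by Theorem \ref{thm:shapes}(iii). We thus reach a sectional path of length at least $l-2c$ from some $\tau^{-a}U_0$, with $0\leq a<c$, to $\tau^{-c}U_0$. For large $l$, this contradicts (R3).
\end{proof}

\begin{proposition}\label{prop:paths}
Let $U_0\to U_1\to\cdots$ be an infinite path in $\Gamma_A$ that passes through each module only finitely often. If $U_i\notin\cX_0$ for infinitely many $i$, then some $U_i$ is remote.
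\end{proposition}

\begin{proof}
We may assume that the path lies in a non-regular component. By Proposition \ref{prop:X0}, after deleting an initial part we have $U_i\notin\cX_0$ for all $i$. Each $U_i$ is then non-periodic, and left or right stable.

Suppose first that infinitely many $U_i$ are not left stable. Then the path passes through $\tau^{-j}P$ for some right stable projective $P$ and infinitely many $j$. These modules are not in $\cX_0$, so the component $\cC$ of $\cO^+$ containing the orbit of $P$ is infinite. In particular, this orbit is adjacent to another one. By (R2), there is an infinite path in $|\cC|$ passing through $\tau^{-j}P$ for all large $j$. By Lemma \ref{lem:clear}, $\tau^{-j}P$ is clear, and hence remote, for all large $j$.

Otherwise, we may assume that all $U_i$ are left stable. We claim:
\begin{equation}\label{eq:noleft}
\text{for each $X\in\ind A$, the path meets only finitely many $\tau^jX$ with $j\geq0$.}
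\end{equation}
If this fails for $X$, there are $1\leq i<i'$ and $a>0$ such that $U_i$ is in the orbit of $X$ and $U_{i'}=\tau^aU_i$. The path
$$\tau^aU_i\to\tau^{a-1}U_{i-1}\to\tau^{a-1}U_i\to\dots\to U_{i-1}\to U_i$$
then closes an oriented cycle of non-periodic left stable modules. By Theorem \ref{thm:shapes}(iii), the orbit of $X$ lies in a finite component of $\cO^-$. So $\tau^jX\in\cX_0$ for all large $j$, a contradiction.

Applying \eqref{eq:noleft} to the injectives, we see that almost all $U_i$ are right stable. A final part of the path therefore lies in $|\cC|$ for one component $\cC$ of $\cO^+$. If $\cC$ were finite, this part would avoid $\cR^+(\cC)$. It would then consist of modules $\tau^jX_x$ with $x\in\cC$ and $j>0$, contrary to \eqref{eq:noleft}. So $\cC$ is infinite, and Lemma \ref{lem:clear} applies.
\end{proof}

\subsection{Subadditive functions at remote modules}

The following proof combines the method of subadditive functions \cite{HPR,We} with Riedtmann's construction of functors on mesh categories \cite{Rie}.

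\begin{proposition}\label{prop:bounded}
Let $\mu$ be a non-negative function on the isomorphism classes of $\modu A$, additive on direct sums, such that
$$\mu(\tau^{-1}X)=\mu(X)\quad\text{and}\quad\mu(E(X))\leq2\mu(X)\qquad\text{for all clear }X .$$
If $U$ is remote and $\mu(U)>0$, then $m(U,-)$ is bounded on $\ind A$.
\end{proposition}

\begin{proof}
\emph{The shape of the orbit graph.} Suppose first that $U$ is not periodic, and let $\cC$ be the component of its orbit in $\cO^+$. By (R2), every orbit in $\cC$ contains a successor of $U$, hence a clear module. Also, $E(\tau^{-1}X)\cong\tau^{-1}E(X)$ for clear $X$. So for $x,y\in\cC$ the numbers
$$d_x=\mu(X),\qquad a_{xy}=\text{the number of indecomposable summands of $E(X)$ in $y$},$$
the latter counted with multiplicities, do not depend on the clear module $X\in x$.

For $l\in\ZZ$, let $a_{xy}(l)$ be the number of arrows $\tau^{-j}X_x\to\tau^{-j-l}X_y$ for large $j$. Then $a_{xy}=\sum_la_{xy}(l)$, and $a_{xy}(l)=a_{yx}(1-l)$ by (R2). Hence $a_{xy}=a_{yx}$, and $a_{xx}$ is even. The hypothesis gives
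$$\sum_ya_{xy}d_y\leq2d_x .$$
Since $\cC$ is connected and $\mu(U)>0$, all $d_x$ are positive.

Suppose that $\cC$ is finite. As $U$ is remote, its component in $\Gamma_A$ is regular. By Theorem \ref{thm:shapes}(ii), it has the form $\ZZ\Delta$ for a finite acyclic quiver $\Delta$, whose underlying graph has adjacency matrix $(a_{xy})$. A finite connected graph with a positive subadditive function is Dynkin or Euclidean \cite{HPR}. The dimensions of the modules on the successive copies of $\Delta$ form positive vectors $\Phi^jv$, $j\in\ZZ$, where $\Phi$ is a Coxeter transformation. In these types, $(\Phi^h-1)^2=0$ for some $h>0$. So $\Phi^{hj}v=v+j(\Phi^h-1)v$ for all $j\in\ZZ$, and positivity forces $\Phi^hv=v$. The component thus has modules of bounded dimension, and is finite by Auslander's theorem \cite[VI.1]{ARS}. This is absurd.

So $\cC$ is infinite. Then $a_{xx}=0$ for all $x$, since $a_{xx}\geq2$ would leave $x$ without other adjacent vertices. By \cite{HPR}, the infinite connected graph $\Delta$ with adjacency matrix $(a_{xy})$, having a positive subadditive function, is one of the trees $A_\infty$, $A_\infty^\infty$, $D_\infty$.

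\emph{A covering.} We claim that, whether or not $U$ is periodic, there are a tree $\Delta$ of one of these three types, a vertex $u$ of $\ZZ\Delta$, and a map $\pi$ from the set $\Sigma$ of successors of $u$ to the clear modules, such that
$$\pi u=U,\qquad\pi(\tau^{-1}v)=\tau^{-1}\pi v,\qquad E(\pi v)\cong\bigoplus_{v\to v'}\pi v'\qquad(v\in\Sigma),$$
where the summands in the last sum are pairwise non-isomorphic.

If $U$ is periodic, its component is a stable tube, and we restrict the covering map from $\ZZ A_\infty$. Otherwise, take $\Delta$ as above and $u$ over the orbit of $U$. The geodesic in $\Delta$ from this orbit to a vertex $x$ lifts uniquely to a path in $\ZZ\Delta$ starting at $u$, and to a path in $\Gamma_A$ starting at $U$. Call their ends $u_x$ and $U_x$. Then $\Sigma$ consists of the $\tau^{-j}u_x$ with $j\geq0$, and $\pi(\tau^{-j}u_x)=\tau^{-j}U_x$ has the required properties. In this case $\pi$ is injective.

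\emph{The bound.} All paths from $u$ to a given $v\in\Sigma$ have the same length, which we call the level of $v$. We attach irreducible morphisms to the arrows of $\Sigma$ by induction on the level of the source. Once this is done for the arrows starting at $v$, they form a minimal left almost split morphism $\pi v\to\bigoplus\pi v'$. We attach the components of its cokernel to the arrows $v'\to\tau^{-1}v$. On arrows not obtained in this way, we choose arbitrary irreducible morphisms. All mesh relations starting in $\Sigma$ then hold.

Let $Z\in\ind A$. A morphism $\pi v\to Z$ is the sum of a morphism factoring through $E(\pi v)$ and, if $\pi v=Z$, a scalar. By iteration and (R1), $\Hom(U,Z)$ is spanned modulo $\rad^\infty$ by the compositions along paths from $u$ to vertices of $\pi^{-1}(Z)$. Writing $k(\ZZ\Delta)$ for the mesh category, we obtain
$$m(U,Z)\leq\sum_{v\in\pi^{-1}(Z)}\dim k(\ZZ\Delta)(u,v).$$
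Each space on the right can be computed in $k(\ZZ\Delta')$ for a large finite subtree $\Delta'$ of type $A$ or $D$. It is thus a morphism space between indecomposables in the derived category of a quiver of this type \cite{Ha}, and has dimension at most $2$. If $\pi$ is injective, we get $m(U,Z)\leq2$. If $U$ has quasi-length $a$ in a tube, then $\pi^{-1}(Z)$ lies in one $\tau$-orbit of $\ZZ A_\infty$. On each such orbit, $k(\ZZ A_\infty)(u,-)$ is non-zero at no more than $a$ vertices, and is one-dimensional there. So $m(U,Z)\leq a$.
\end{proof}

\section{Generic modules and the infinite radical}\label{sec:main}

\subsection{Morphisms to a generic module modulo $\rad^\infty$}

Let $A$ be tame and let $G$ be a generic module, with the notation of Section \ref{sec:generic}. For $U\in\modu A$, let $\rad^\infty(U,G)$ be the set of compositions
$$U\xrightarrow{\ a\ }Y\longrightarrow G,\qquad Y\in\modu A,\quad a\in\rad^\infty(U,Y).$$
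This is a $K$-subspace of $\Hom(U,G)$, functorial in $U$. We put
$$Q_G(U)=\Hom(U,G)/\rad^\infty(U,G),\qquad\mu_G(U)=\dim_KQ_G(U).$$

\begin{lemma}\label{lem:sub}
For non-injective $X\in\ind A$, we have $\mu_G(E(X))\leq\mu_G(X)+\mu_G(\tau^{-1}X)$.
\end{lemma}

\begin{proof}
We show that $Q_G(\tau^{-1}X)\to Q_G(E(X))\to Q_G(X)$ is exact. Let $f\colon X\to E(X)$ be the left almost split morphism. For $Y\in\modu A$, we have $\rad^{n+1}(X,Y)=\rad^n(E(X),Y)f$. So $\rad^\infty(X,Y)=\rad^\infty(E(X),Y)f$ by (R1). Therefore, if $h\colon E(X)\to G$ satisfies $hf\in\rad^\infty(X,G)$, then $hf=h'f$ for some $h'\in\rad^\infty(E(X),G)$. The morphism $h-h'$ factors through the cokernel $\tau^{-1}X$ of $f$.
\end{proof}

\begin{lemma}\label{lem:tau}
If $X$ is clear, then $\mu_G(\tau^{-1}X)=\mu_G(X)$.
\end{lemma}

\begin{proof}
View $G$ as a module over the finite-dimensional $K$-algebra $\Lambda=A\otimes_kK$. We first check that $\tau_\Lambda G\cong G$ up to injective summands.

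Choose a presentation $P_1\otimes R\to P_0\otimes R\to H\to0$ over $A\otimes R$, with $P_0,P_1\in\modu A$ projective. Let $H'$ be the kernel of the induced morphism $\nu P_1\otimes R\to\nu P_0\otimes R$, where $\nu=DA\otimes_A-$. Up to injective summands, $H'\otimes_RK$ is $\tau_\Lambda G$ and, for almost all $\lambda$, the specialization $H'_\lambda$ is $\tau H_\lambda$. By Theorem \ref{thm:CB}, $\tau H_\lambda\cong H_\lambda$ for almost all $\lambda$. There are finitely many injectives of each dimension, so for one injective $I$ we have $H'_\lambda\cong H_\lambda\oplus I$ for infinitely many $\lambda$. The $R$-module $\Hom_{A\otimes R}(H\oplus(I\otimes R),H')$ is the kernel of a matrix over $R$, so its formation commutes with specialization at almost all $\lambda$. One of these isomorphisms therefore lifts to a morphism over $R$. The lift has non-zero determinant, and gives $H'\otimes_RK\cong G\oplus(I\otimes K)$, as required.

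For $U\in\modu A$, we have $\Hom_A(U,G)=\Hom_\Lambda(U\otimes K,G)$. Let $\underline{\Hom}(U,G)$ and $\overline{\Hom}(U,G)$ be the quotients of this space by the morphisms factoring through projective, respectively injective, $\Lambda$-modules. The morphisms killed are the sums of compositions $U\to A\to G$, respectively $U\to DA\to G$. The AR translation is an equivalence from the projectively stable to the injectively stable category, and it commutes with $-\otimes K$. So $\tau_\Lambda$ gives $K$-linear isomorphisms
\begin{equation}\label{eq:tau}
\underline{\Hom}(U,G)\cong\overline{\Hom}(\tau U,G),
\end{equation}
natural in $U\in\underline{\modu}\,A$.

In either stable category of $A$, the image of $\rad^n$ is the $n$-th power of the radical of that category. By (R1), the image of $\rad^\infty$ is the intersection of these powers. The equivalence $\tau$ thus identifies the two images of $\rad^\infty$. By naturality, \eqref{eq:tau} identifies the image of $\rad^\infty(U,G)$ with that of $\rad^\infty(\tau U,G)$.

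Now take $U=\tau^{-1}X$. No successor of $X$ is projective or injective, so (R1) gives $\Hom(U,A)=\rad^\infty(U,A)$ and $\Hom(X,DA)=\rad^\infty(X,DA)$. The quotients of the two sides of \eqref{eq:tau} by the above images are therefore $Q_G(U)$ and $Q_G(X)$.
\end{proof}

\begin{proposition}\label{prop:vanish}
If $U$ is remote, then $\mu_G(U)=0$.
\end{proposition}

\begin{proof}
Suppose that $\mu_G(U)>0$. By Lemmas \ref{lem:sub} and \ref{lem:tau}, Proposition \ref{prop:bounded} applies to $\mu_G$. So $m(U,-)$ is bounded on $\ind A$. It vanishes outside the component $\Gamma$ of $U$.

We count the indecomposable summands of $M_n$ that lie in $\Gamma$. Fix $d\geq1$. By Theorem \ref{thm:CB}(i) and Lemma \ref{lem:limit}(ii), there are $o(n)$ such summands of dimension at most $d$. There are at most $(\dim M_n)/d$ others, and $\dim M_n=O(n)$. Since $d$ is arbitrary, the total number is $o(n)$. Hence $m(U,M_n)=o(n)$.

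On the other hand, choose $\varphi\colon U\to G$ with non-zero class in $Q_G(U)$. After multiplication by a non-zero polynomial, it takes values in some $M_{n_0}$. The morphisms $t^i\varphi$, for $0\leq i\leq n-n_0$, take values in $M_n$. Their classes in $Q_G(U)$ are linearly independent over $k$, because $Q_G(U)$ is a vector space over $k(t)$. Since $\rad^\infty(U,M_n)$ maps into $\rad^\infty(U,G)$, we get $m(U,M_n)>n-n_0$. This is a contradiction.
\end{proof}

\subsection{The tame case}

\begin{theorem}\label{thm:generic}
Let $A$ be tame. For almost all generic modules $G$, up to isomorphism, we have $\mu_G=0$. For such $G$, each finite-dimensional submodule $N\subset G$ lies in a finite-dimensional submodule $N'\subset G$ such that the inclusion $N\to N'$ belongs to $\rad^\infty$.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:finite} and \ref{prop:X0}, the set $\cX_0$ carries only finitely many generic modules. Let $G$ be any other generic module, and suppose that $\mu_G(U)>0$ for some $U\in\ind A$.

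Consider finite paths $U=U_0\to\dots\to U_i$ in $\Gamma_A$ with an irreducible morphism attached to each arrow. Call such a path \emph{good} if its composition $f\colon U\to U_i$ satisfies $\psi f\notin\rad^\infty(U,G)$ for some $\psi\colon U_i\to G$. The trivial path is good, and initial parts of good paths are good.

We claim that each good path extends to a strictly longer good path ending outside $\cX_0$. Let $f$ and $\psi$ be as above. After multiplying $\psi$ by a non-zero polynomial, we may assume that it takes values in some $M_{n_0}$. Write $M_n=M_n'\oplus M_n''$, where $M_n'$ collects the summands from $\cX_0\cup\{U_i\}$. By the choice of $G$ and Lemma \ref{lem:limit}(ii), we have $\dim M_n'=o(n)$. Hence $\dim\Hom(U,M_n')=o(n)$.

The morphisms $t^j\psi f\colon U\to M_n$, for $0\leq j\leq n-n_0$, have $k$-linearly independent classes in $Q_G(U)$. For large $n$, one of these classes is therefore not in the image of $\Hom(U,M_n')$. For the corresponding $j$, there is an indecomposable summand $Z$ of $M_n''$ such that
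$$\iota gf\notin\rad^\infty(U,G),$$
where $g\colon U_i\to Z$ is the component of $t^j\psi$ and $\iota\colon Z\to G$ is the inclusion. Since $Z\not\cong U_i$, the morphism $g$ is radical. By (R1), it is congruent modulo $\rad^\infty$ to a sum of compositions of irreducible morphisms along non-trivial paths. One of these compositions, say $g'$, satisfies $\iota g'f\notin\rad^\infty(U,G)$. As $Z\notin\cX_0$, this proves the claim.

By iteration, we get an infinite path $U_0\to U_1\to\cdots$ whose initial parts are all good, and with $U_i\notin\cX_0$ for infinitely many $i$. Goodness gives $\mu_G(U_i)>0$ for all $i$. It also shows that the composition $U\to U_i$ lies in $\rad^i$ but not in $\rad^\infty$. By (R1), the path passes through each module only finitely often. Some $U_i$ is then remote by Proposition \ref{prop:paths}, which contradicts Proposition \ref{prop:vanish}. Hence $\mu_G=0$.

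Finally, let $N\subset G$ be finite-dimensional. Since $Q_G(N)=0$, the inclusion factors as $N\xrightarrow{a}Y\xrightarrow{b}G$ with $Y\in\modu A$ and $a\in\rad^\infty$. We take $N'=b(Y)$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:chain}
If $A$ is not domestic, there is an infinite chain $0\neq N_0\subset N_1\subset\cdots$ of finite-dimensional $A$-modules such that every inclusion $N_i\to N_{i+1}$ lies in $\rad^\infty$.
\end{theorem}

\begin{proof}
If $A$ is tame, it has infinitely many generic modules by Theorem \ref{thm:CB}(iii). We choose one with $\mu_G=0$ and apply Theorem \ref{thm:generic} repeatedly, starting from any non-zero finite-dimensional submodule.

Otherwise $A$ is wild, by Drozd's theorem \cite{Dr,CB1}. Let $B$ be a tame algebra that is not domestic, for instance a tubular algebra \cite{Rin}. There is a full exact embedding of $\modu B$ into the category of finite-dimensional $k\langle x,y\rangle$-modules \cite{Br}. Composing it with the functor in the definition of wildness, we get a faithful exact functor $T\colon\modu B\to\modu A$ that preserves indecomposability. A faithful exact functor sends non-isomorphisms to non-isomorphisms. So $T$ maps the radical into the radical, and hence the infinite radical into the infinite radical. We apply $T$ to a chain for $B$.
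\end{proof}

An ideal of $\modu A$ is \emph{T-nilpotent} on one side if every sequence $X_0\to X_1\to\cdots$ of morphisms in the ideal has a finite initial part with zero composition. T-nilpotency on the other side is the same condition for sequences $\cdots\to X_1\to X_0$.

\begin{theorem}\label{thm:KS}
Suppose that $\bigcap_{m\geq1}(\rad^\infty)^m=0$, or that $\rad^\infty$ is T-nilpotent on either side. Then $A$ is domestic.
\end{theorem}

\begin{proof}
Suppose that $A$ is not domestic, and take a chain as in Theorem \ref{thm:chain}. The injective envelope $N_0\to I$ factors through each inclusion $N_0\to N_m$. It is thus a non-zero morphism lying in $(\rad^\infty)^m$ for all $m$. The chain itself violates the first T-nilpotency condition. The opposite algebra is not domestic either, and the $k$-dual of a chain for it violates the second.
\end{proof}

\section{Examples and remarks}\label{sec:examples}

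\begin{example}\label{ex:Kronecker}
Let $A$ be the Kronecker algebra. Its generic module is $G=(K\rightrightarrows K)$, with the arrows acting by $1$ and $t$. For $L=(k\rightrightarrows k+kt)$, the module $M_n$ is the indecomposable preprojective of dimension vector $(n+1,n+2)$. The preprojective component consists of two $\tau$-orbits, so almost all of it lies in $\cX_0$, and $\cX_0$ carries $G$.

Every finite-dimensional submodule $N\subset G$ is preprojective, and so satisfies $\rad^\infty(-,N)=0$. Thus $\mu_G=\rho_G\neq0$, and the exceptions in Theorem \ref{thm:generic} cannot be omitted. Here $m(A,M_n)=2n+3$ grows linearly, which is the behaviour that Proposition \ref{prop:bounded} excludes at remote modules.
\end{example}

\begin{remark}
The converse of Theorem \ref{thm:KS} is false. The powers of the radical can be continued transfinitely, with $\rad^\omega=\rad^\infty$ and $\rad^{\omega\cdot2}=\bigcap_m(\rad^\infty)^m$. For each $n$, Schr\"oer \cite{Sch} found domestic special biserial algebras with $\rad^{\omega\cdot n}\neq0$. He also proved that a special biserial algebra is domestic if and only if $\rad^{\omega^2}=0$. The corresponding question for arbitrary algebras is closely related to Prest's conjecture on the Krull--Gabriel dimension, see \cite{Kr,Pr}. Theorem \ref{thm:KS} shows that $\rad^{\omega\cdot2}=0$ implies domestic type. We make no claim about higher transfinite powers.
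\end{remark}

\end{document}
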